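\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}\nc{\ol}{\overline}\nc{\wt}{\widetilde}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BG}{\mathbb G}
\nc{\BN}{\mathbb N}\nc{\BP}{\mathbb P}\nc{\BZ}{\mathbb Z}
\nc{\bF}{\mathbf F}\nc{\bO}{\mathbf O}\nc{\bq}{\mathbf q}
\nc{\CC}{\mathcal C}\nc{\CD}{\mathcal D}\nc{\CE}{\mathcal E}
\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}\nc{\CH}{\mathcal H}
\nc{\CL}{\mathcal L}\nc{\CM}{\mathcal M}\nc{\CO}{\mathcal O}
\nc{\CR}{\mathcal R}\nc{\CS}{\mathcal S}\nc{\CW}{\mathcal W}
\nc{\CX}{\mathcal X}\nc{\CY}{\mathcal Y}\nc{\CZ}{\mathcal Z}
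\nc{\fB}{\mathfrak B}\nc{\fJ}{\mathfrak J}\nc{\fg}{\mathfrak g}
\nc{\sE}{\mathsf E}\nc{\sL}{\mathsf L}\nc{\sM}{\mathsf M}\nc{\sN}{\mathsf N}
\nc{\Gr}{\on{Gr}}\nc{\Bun}{\on{Bun}}\nc{\BunBb}{\ol{\Bun}_B}
\nc{\Conf}{\on{Conf}}\nc{\IC}{\on{IC}}\nc{\Vac}{\on{Vac}}\nc{\Sat}{\on{Sat}}
\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}\nc{\Ext}{\on{Ext}}
\nc{\Rep}{\on{Rep}}\nc{\Vect}{\on{Vect}}\nc{\Shv}{\on{Shv}}
\nc{\Sym}{\on{Sym}}\nc{\ch}{\on{ch}}\nc{\Eu}{\on{Eu}}\nc{\ind}{\on{ind}}
\nc{\ca}{\check\alpha}\nc{\Je}{\fJ^{\on{enh}}}

\begin{document}

\title[Spherical varieties and Nichols algebras]
{On Nichols algebras arising in the metaplectic\\ relative Langlands theory}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Consider a strongly tempered spherical variety $H\backslash G$, possibly Whittaker induced, and a metaplectic cover of $G$, of any order, that splits over $H$. We attach to them a finite-dimensional Nichols algebra. Our main result identifies the graded Hecke eigen-objects among twisted perverse sheaves on the loop space of $H\backslash G$ with modules over its Drinfeld double. The Ginzburg--Rallis model and three of its relatives give the exceptional Nichols algebras $\fg(2,6)$, $\fg(4,6)$, $\fg(8,6)$ and $\mathfrak{el}(5;5)$.
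\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{Framework: the FLE and its relatives}

\sssec{}

The Fundamental Local Equivalence (FLE) describes twisted Whittaker sheaves on the affine Grassmannian of $G$ in terms of the Langlands dual quantum group. Its parameter is a quadratic form $q$ on the coweight lattice $\Lambda$.

Suppose that $q$ takes values in roots of unity. Away from small torsion, Gaitsgory \cite{Ga1} proved that the direct image of the vacuum Whittaker sheaf from the Zastava space is the factorization algebra of the quantum group. Gaitsgory and Lysenko \cite{GL2} proved the ``small'' FLE, which says that graded Hecke eigen-objects in the Whittaker category are graded modules over the small quantum group.

\sssec{}

In the relative Langlands program \cite{BZSV}, the Whittaker condition is replaced by equivariance for a spherical subgroup $H$ against a character $\chi$. That program concerns the case $q=1$, and one would like to know what it becomes for other $q$.

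So far the answer has been a list of examples, predicted by Gaiotto and indexed by the basic classical Lie superalgebras. For generic $q$, several of these predictions are proved in \cite{BFT,TY1,FTY}. At roots of unity, Travkin and Yang \cite{TY2} have proved an Iwahori version in cotangent type, under a restriction on the order of $q$. They also indicate how the arguments of \cite{GL2} then give the small equivalence in those cases.

In these works the quantum supergroup is known in advance and is matched with the geometry. It is remarked in \cite{BFT,TY1} that no quantum extension of \cite{BZSV} is known beyond Gaiotto's list.

\sssec{}

The twisted category is defined as soon as $q$ is trivial on $H$. If one wants $q$ to move in a family, this is very restrictive. But $q$ can also be trivial on $H$ at an isolated root of unity, for instance when its order is the Dynkin index of the reductive part of $H$. In that case there is no complex Lie superalgebra to quantize, and the dual object has to be extracted from $H\backslash G$ itself.

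\ssec{What is proved here?}

\sssec{}

We work with any \emph{spherical datum} $(G,H,\chi)$, see Sect.~\ref{sss:datum}. The main requirement is that $H$ act freely on an open subset of the flag variety. Let $q$ be any metaplectic parameter that is trivial on $H$.

Let $\CC$ be the category of $q$-twisted $(H(\!(t)\!),\chi)$-equivariant perverse sheaves on the affine Grassmannian. As in \cite{FGV,GN}, we define it through a global model. The metaplectic dual group $G^\sharp$ acts on it by Hecke functors.

The $B$-stable prime divisors of $H\backslash G$, called \emph{colors}, give a family $\Pi$ of coweights. Some of these are simple coroots. Let $\Theta$ consist of the Weyl translates of the others. Let $\ell_\alpha$ be the order of $q(\ca)$, and put $\bq(\lambda)=(-1)^{\langle 2\rho,\lambda\rangle}q(\lambda)$. Our main results, Theorems \ref{t:A} and \ref{t:B}, say the following.

\begin{itemize}

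\item In the braided category of $\Lambda$-graded vector spaces defined by $\bq$, there is a unique Nichols algebra $\fB$ with character
\begin{equation}\label{e:char}
\prod_{\alpha>0}\frac{1-e^{-\ell_\alpha\ca}}{1-e^{-\ca}}\cdot\prod_{\beta\in\Theta^+}(1+e^{-\beta}).
\end{equation}
Its factorization algebra is the direct image of the vacuum sheaf from the Zastava space of $H\backslash G$.

\item If $\Pi$ is linearly independent and $q$ avoids small torsion, then $\fB$ has exactly one generator for each color.

\item For every $q$ there is an equivalence of abelian categories
$$\CC\underset{\Rep(G^\sharp)}\otimes\Rep(T^\sharp)\;\simeq\;\{\text{finite-dimensional Yetter--Drinfeld $\fB$-modules}\}.$$

\end{itemize}

\sssec{}\label{sss:table}

For the Whittaker datum, this is the abelian form of the small FLE, with no condition on $q$. For the Gan--Gross--Prasad data, it gives the small quantum supergroups of Gaiotto's list. For $q=1$, the double of $\fB$ is the exterior algebra on a space with weights $\Theta$, which is Koszul dual to the answer predicted in \cite{BZSV}.

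There are also four examples that belong to none of these theories. They are the Ginzburg--Rallis model and three of its relatives from \cite{WZ}:
$$
\begin{array}{c|c|c|c|c}
G&\text{order of }q(\ca)&\Theta\text{: the weights of}&\dim\fB&\text{type of }\fB\\ \hline
PGL_6&3&\wedge^3\BC^6&2^{10}3^{15}&\fg(2,6)\\
PSO_{12}&3&\text{a half-spin module}&2^{16}3^{30}&\fg(4,6)\\
E_7^{\on{ad}}&3&\text{the module }\BC^{56}&2^{28}3^{63}&\fg(8,6)\\
PSp_{10}&5&\text{the spin module}&2^{16}5^{25}&\mathfrak{el}(5;5)
\end{array}
$$
These Nichols algebras are isolated entries of Heckenberger's classification \cite{He2}. They are named in \cite{AA} after simple Lie superalgebras that exist only in characteristic $3$ or $5$, see \cite{CE,El}. Here the numbers $3$ and $5$ arise as the Dynkin index of $PGL_2\subset H$.

\begin{rem}
We do not treat derived categories or the braided structure. Nor do we compare the global model with the local one; for that question see \cite{TY1}.
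\end{rem}

\ssec{Strategy of proof: doing without the quantum group}

\sssec{}

In \cite{Ga1}, the factorization algebra is identified by deforming $q$ and using Lusztig's quantum Frobenius. In the four examples above $q$ cannot be deformed. What we keep from \cite{Ga1} is the idea of comparing Euler characteristics.

We first show that the direct image $\Omega$ of the vacuum sheaf is perverse, so that it corresponds to \emph{some} Hopf algebra. By the decomposition theorem, this is a Nichols algebra, and so it is determined by its character. We compute the character from a functional equation for each simple root. This is a geometric form of the Casselman--Shalika method, as developed for spherical varieties in \cite{Sa,SW}, where the set $\Theta$ also appears.

To see that the colors generate, we realize the Weyl group inside Heckenberger's Weyl groupoid. A link between that groupoid and series of Gauss sums was found earlier in \cite{SaWh}.

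\sssec{}

For the equivalence, we use the description in \cite{Ga2,GL2} of the semi-infinite IC sheaf as a colimit. It expresses the fibers of the Jacquet functor on $\CF$ through the fibers of $\CF\star V_\lambda$ for large $\lambda$. In degree $0$ this gives full faithfulness, by a dimension count. In degree $1$ it gives essential surjectivity. No step depends on a classification.

\ssec{Organization of the paper}

In Sect.~\ref{s:data} we introduce spherical data and study orbits on the affine Grassmannian. In Sect.~\ref{s:cat} we define $\CC$ and state the main results. Sect.~\ref{s:est} contains the cohomological estimates and the computation of Euler characteristics. In Sect.~\ref{s:Jac} we construct the Jacquet functor and prove Theorem \ref{t:A}. In Sect.~\ref{s:equiv} we prove Theorem \ref{t:B}.

\ssec{Notations and conventions}

\sssec{}

We work over $\BC$. By a sheaf we mean a complex of D-modules, and by a perverse sheaf a holonomic D-module. Sheaves on prestacks are defined by means of $!$-pullbacks. We write $\Eu$ for the Euler characteristic.

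The decomposition theorem is used in the form proved in \cite{Mo}: the direct image of a semisimple holonomic D-module under a projective map is a sum of shifts of semisimple ones.

\sssec{}

The group $G$ is connected reductive, with Borel subgroup $B=TN$, opposite unipotent subgroup $N^-$ and Weyl group $W$. We denote roots by $\alpha$ and coroots by $\ca$, and put $|\lambda|=\langle2\rho,\lambda\rangle$. For a simple root $\alpha$, we let $P_\alpha=L_\alpha N_\alpha$ be the subminimal parabolic and $u_{-\alpha}:\BG_a\to L_\alpha$ the negative root subgroup.

We fix an elliptic curve $C$, with origin $x$ and invariant form $dz$. This spares us all twists by the canonical bundle, and gives $\dim\Bun_G=0$. We let $t$ be a rational uniformizer at $x$, and put $\bO=\BC[\![t]\!]$, $\bF=\BC(\!(t)\!)$ and $\Gr=G(\bF)/G(\bO)$.

\section{Spherical data}\label{s:data}

This section sets up the input of the theory and describes the orbits of $H(\bF)$ on $\Gr$.

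\ssec{The hypotheses}

\sssec{}\label{sss:datum}

Let $LU^-$ be a parabolic opposite to a standard one, and let $H_0\subset L$ be a connected reductive subgroup. Put $H=H_0U^-$, and let $\chi:H\to\BG_a$ be a character. We say that a simple root is \emph{of type T} if it is a root of $L$, and \emph{of type U} otherwise. We call $(G,H,\chi)$ a \emph{spherical datum} if:

\begin{itemize}

\item $HB$ is open in $G$, and $H\cap B=1$;

\item $H\cap P_\alpha\simeq\BG_m$ for $\alpha$ of type T, and $\chi\circ u_{-\alpha}\neq0$ for $\alpha$ of type U;

\item $H$ is unimodular.

\end{itemize}

The variety $X=H\backslash G$ is quasi-affine. We denote its base point by $o$.

\sssec{}

For a weight $\xi$, let $f_\xi$ be the rational function on $X$ with $f_\xi(ob)=\xi(b)$ for $b\in B$. A color $D$ defines a coweight $\nu$ by $\langle\xi,\nu\rangle=\on{ord}_D(f_\xi)$. Let $\Pi$ be the family of these coweights.

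No color is $G$-stable, so each one meets $oP_\alpha$ for some $\alpha$. We then say that $\alpha$ \emph{moves} it. A root of type U moves one color, a Schubert divisor, whose coweight is $\ca$.

Let $\alpha$ be of type T. Then $H\cap P_\alpha$ acts on $P_\alpha/B$ with one free orbit and two fixed points, so $\alpha$ moves two colors. We can represent a fixed point by $p\in P_\alpha$ such that $p^{-1}(H\cap P_\alpha)p$ is the image of a coweight $\nu$ with $\langle\alpha,\nu\rangle=1$. Then $op\,u_{-\alpha}(t)=op\,u_{-\alpha}(1)\,t^\nu$, so $\nu$ is the coweight of this color. The other fixed point gives $-s_\alpha(\nu)$. Denoting the two coweights by $\nu_\alpha^\pm$, we have
\begin{equation}\label{e:colors}
\nu_\alpha^++\nu_\alpha^-=\ca,\qquad\langle\alpha,\nu_\alpha^\pm\rangle=1,\qquad|\nu_\alpha^\pm|=1.
\end{equation}
For the last equality, note that $H\cap P_\alpha$ acts with determinant $1$ on $\fg/\mathfrak h$, and hence on $\mathfrak p_\alpha$. This says that $\langle2\rho-\alpha,\nu_\alpha^\pm\rangle=0$.

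\sssec{}

We write $\mu\le\eta$ if $\eta-\mu$ lies in the real cone spanned by $\Pi$. Equivalently, $\langle\xi,\eta-\mu\rangle\ge0$ whenever $f_\xi$ is regular. By \eqref{e:colors}, positive coroots are $>0$, and $\mu<\eta$ implies $|\mu|<|\eta|$. In particular, only finitely many dominant coweights lie below a given coweight, and none is $<0$.

Let $\Theta$ be the set of $W$-translates of the $\nu_\alpha^\pm$. If $\nu_\alpha^+=\nu_\alpha^-$, its translates are counted twice. Put $\Theta^+=\{\beta\in\Theta:\beta>0\}$.

\ssec{The parameter}

\sssec{}

Let $q$ be a $W$-invariant quadratic form on $\Lambda$ with values in roots of unity, and let $b$ be its bilinear form. We assume that $b(\ca,\lambda)=q(\ca)^{\langle\alpha,\lambda\rangle}$. We also assume that $q$ is \emph{trivial on $H$}, i.e., that $q(\lambda)=1$ whenever $\lambda$ is conjugate to a cocharacter of $H$. In particular, $q(\nu_\alpha^\pm)=1$.

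By \cite[Sect.~3]{GL1}, $q$ comes from a degree $4$ cohomology class of $BG$ that vanishes on $BH$. It therefore defines a translation-invariant factorization gerbe $\CG^G$ on the affine Grassmannian, and a gerbe on $\Bun_G$ denoted in the same way. Their restrictions to $H$ are trivial, and we fix a translation-invariant trivialization.

The metaplectic dual group $G^\sharp$ has weight lattice $\Lambda^\sharp=\ker(b)$ and roots $\ell_\alpha\ca$. We denote its torus by $T^\sharp$ and its positive nilpotent subalgebra by $\mathfrak n^\sharp$.

\sssec{}

We say that $q$ \emph{avoids small torsion} if $\ell_\alpha>\max(1,-\langle\alpha,\nu\rangle)$ for all simple $\alpha$ and all $\nu\in\Pi$. This condition is used only in Theorem \ref{t:A}(b).

\ssec{Examples}

\sssec{}

The first example is the Whittaker datum $H=N^-$. Others are the Bessel data for $SO_m\times SO_n$ and $GL_m\times GL_n$ with $n-m$ odd, and the diagonal $PGL_2\subset PGL_2^3$.

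\sssec{}\label{sss:sporadic}

Let $G$ be one of the four groups of Sect.~\ref{sss:table}. Let the simple roots $\beta_1,\beta_2,\beta_3$ of $L$ be those with Bourbaki labels $2,5,7$ for $E_7$, and $1,3,5$ otherwise. One of the remaining simple roots is joined to $\beta_1$ and $\beta_2$, another to $\beta_2$ and $\beta_3$, and the rest to none of the three. So the abelianization of $U^-$ is the sum of $\BC^2\otimes\BC^2$, of a second $\BC^2\otimes\BC^2$, and of some lines.

Take $\chi$ non-degenerate on each summand. It identifies the three projective lines on which $L$ acts, and its stabilizer $H_0$ maps isomorphically onto the diagonal $PGL_2$. Choose $\chi$ so that $B\cap L$ gives three distinct points of $\BP^1$. Since $PGL_2$ acts simply transitively on such triples, we obtain a spherical datum.

By \eqref{e:colors}, $\Pi$ consists of the simple coroots outside $L$ and of the three coweights
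$$\nu_i=\tfrac12(\check\beta_1+\check\beta_2+\check\beta_3)-\check\beta_i.$$
It is linearly independent. The $\nu_i$ are minuscule, and their orbit $\Theta$ is the one in the table.

Let $Q$ be the invariant rational quadratic form with $Q(\nu_i)=1$. Its values on coroots are $4/3$ in the first three cases, and $4/5$ and $8/5$ in the last. The cocharacter lattice of $H_0$ is generated by a conjugate of $\nu_i$, so $q=\exp(2\pi ikQ)$ is trivial on $H$ for every $k\in\BZ$. If $k$ is prime to $3$ (resp., to $5$), then $q$ avoids small torsion.

\ssec{Orbits on the affine Grassmannian}

\sssec{}

Put $S_\mu=N(\bF)t^{-\mu}$ and $O_\eta=H(\bF)t^{-\eta}$, inside $\Gr$. The closure $\ol S_\mu$ is the union of the $S_{\mu+\beta}$, where $\beta$ runs over sums of positive coroots.

All simple roots of $L$ are spherical roots of $H_0\backslash L$, so the valuation cone of this variety is the antidominant chamber. The Cartan decomposition of Luna and Vust (see \cite{LV}, \cite[Sect.~3.3]{GN}), combined with the Iwasawa decomposition, gives
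\begin{equation}\label{e:Cartan}
\Gr=\bigsqcup_\eta O_\eta,\qquad\eta\text{ dominant for }L.
\end{equation}

Let $H_\eta\subset H(\bF)$ be the stabilizer of $t^{-\eta}$, and put $K_\eta=t^\eta H_\eta t^{-\eta}\subset G(\bO)$. Let $O_{\le\eta}\subset\Gr$ be the closed locus of those $g$ for which $\on{val}f(og)\ge-\langle\xi,\eta\rangle$ whenever $f$ lies in the $G$-span of a regular $f_\xi$.

\begin{lem}\label{l:orbits}
Let $\eta$ be dominant for $L$.

\noindent{\em(a)} The subset $K_\eta\cdot B(\bO)$ is open in $G(\bO)$, and $H_\eta$ is connected.

\noindent{\em(b)} If $\eta$ is dominant, then $H_\eta$ lies in $H(\bO)$ and has codimension $|\eta|$ there. If $\eta$ is strictly dominant, then $H_\eta$ is pro-unipotent.

\noindent{\em(c)} We have $O_\eta\subset O_{\le\eta}$. The intersection $S_\mu\cap O_{\le\eta}$ is of finite type, and is empty unless $\mu\le\eta$.
\end{lem}

\begin{proof}
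Suppose first that $\eta$ is dominant. For $u\in N^-(\bO)$ we have $t^{-\eta}ut^\eta\in N^-(\bO)$. If $u$ lies in a suitable Zariski neighborhood of $1$, the reduction of this element lies in $HB$, and the element is uniquely a product $hb$ with $h\in H(\bO)$ and $b\in B(\bO)$. Since $t^\eta bt^{-\eta}\in B(\bO)$, we get $h\in H_\eta$ and $u\in K_\eta B(\bO)$.

Thus $K_\eta$ acts on the irreducible scheme $G(\bO)/B(\bO)$ with a free open orbit. This proves (a). If $\eta$ is only dominant for $L$, apply the same argument to $L$ and note that $U^-(\bO)\subset K_\eta$.

The elements $h$ just constructed are dense in $H_\eta$. They lie in $H(\bO)$, and they reduce to $1$ if $\eta$ is strictly dominant. The birational map from $H$ to $N^-$, through $G/B$, matches $H_\eta$ with $t^{-\eta}N^-(\bO)t^\eta$, which has codimension $|\eta|$ in $N^-(\bO)$. This proves (b).

By (a), the valuation of $f_\xi$ on a dense open subset of $ot^{-\eta}G(\bO)$ is $-\langle\xi,\eta\rangle$. Hence $O_\eta\subset O_{\le\eta}$. Its valuation on $oN(\bF)t^{-\mu}$ is $-\langle\xi,\mu\rangle$, which gives $\mu\le\eta$. Finally, $n\mapsto on$ is a closed embedding of $N$ in the affine closure of $X$, because orbits of unipotent groups are closed. So a bound on the poles of $ont^{-\mu}$ bounds the poles of $n$.
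\end{proof}

The next estimate is proved by the method of \cite{MV}; compare \cite{SW}.

\begin{prop}\label{p:dim}
We have $\dim(S_\mu\cap O_\eta)\le\frac12|\eta-\mu|$.
\end{prop}

\begin{proof}
Let $Z$ be an irreducible subvariety of the intersection. We use induction on $d=\dim Z$. The case $d=0$ follows from Lemma \ref{l:orbits}(c).

Let $d>0$. The closure $\ol Z$ is projective and $\ol Z\cap S_\mu$ is affine, so $\ol Z-S_\mu$ has a component of dimension $d-1$. A dense open part of this component lies in some $S_{\mu+\beta}\cap O_{\eta'}$, with $|\beta|\ge2$ and $\eta'\le\eta$. By induction, $d-1\le\frac12|\eta-\mu|-1$.
\end{proof}

\section{The category attached to a spherical datum}\label{s:cat}

In this section we define $\CC$, following \cite{FGV,GN}, and state the main results.

\ssec{The global model}

\sssec{}

Put $\ol X=\on{Spec}\BC[X]$. Let $\CM$ be the ind-stack of pairs $(E,\sigma)$, where $E$ is a $G$-bundle on $C$, and $\sigma$ is a section over $C-x$ of the associated $\ol X$-bundle that generically lands in $X$. Gluing at $x$ defines a map $\Gr\to\CM$.

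By \eqref{e:Cartan}, a pair $(E,\sigma)$ has a \emph{type} $\eta$ at each point $y\in C$. For $y\neq x$ the type is $\le0$, and it is $0$ exactly when $\sigma(y)\in X$.

The inequalities defining $O_{\le\eta}$, imposed at $x$, cut out a closed algebraic substack $\CM_{\le\eta}$. Let $\CM_\eta\subset\CM_{\le\eta}$ be the locus where the type is $\eta$ at $x$ and $0$ elsewhere. It is open: the $G$-span of each regular $f_\xi$ gives a section of a vector bundle twisted by $\langle\xi,\eta\rangle\cdot x$, and the condition is that these sections vanish nowhere. Note that $\CM_0=\Bun_H$.

\sssec{}

A \emph{modification} between two $S$-points of $\CM$ is an isomorphism between them off a relative divisor $y\subset(C-x)\times S$, along which both sections land in $X$. We identify modifications that agree off a larger such divisor. Let $\CX$ be the prestack with the same objects as $\CM$, and with modifications as morphisms. It is our model for $H(\bF)\backslash\Gr$.

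Near $y$, a modification is a modification of $H$-bundles. So the trivialization of $\CG^G$ over $H$ descends $\CG^G$ from $\CM$ to $\CX$. Taking the residue of $\chi\cdot dz$ along $y$ defines a map $\CX\to B\BG_a$, and the exponential D-module then defines a second gerbe on $\CX$. We write $\Shv(\CX)$ for sheaves twisted by the product of the two gerbes.

Let $\CD\subset\Shv(\CX)$ consist of the objects whose pullback to $\CM$ is bounded, holonomic, and supported on finitely many of the $\CM_{\le\eta}$. Let $\CC\subset\CD$ consist of those whose pullback is perverse.

\sssec{}\label{sss:local}

Let $R$ be a scheme of finite type, with a relative divisor $y$ and an $R$-point $h$ of the loop group of $H$ along $y$. Let $\wt\CM_R$ classify points of $R\times\CM$ for which $\sigma$ lands in $X$ along $y$, together with a trivialization of the resulting $H$-bundle to a high order along $y$. Forgetting the trivialization, and regluing by $h$, give two smooth maps
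\begin{equation}\label{e:corr}
\wt\CM_R\rightrightarrows R\times\CM.
\end{equation}
Their relative dimensions agree, since $H$ is unimodular. Every modification is locally of this form. This has two consequences.

First, all pullbacks that enter the descent datum are locally of the form $\omega_R\boxtimes(-)$. They commute with $!$-extension and $*$-restriction of holonomic sheaves. So these two operations, like their right adjoints, are defined on $\CX$.

Second, if $R$ is smooth, both maps to $\CM$ are smooth. The descent isomorphism then holds for $*$-pullbacks as well, and it can be dualized. For a perverse sheaf, we obtain the dual isomorphism over any $R$ by descent along a proper hypercover by smooth schemes; there is no obstruction, since negative Exts vanish. Hence Verdier duality takes $\CC$ to the category attached to $(q^{-1},-\chi)$. We refer to this simply as \emph{duality}.

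\ssec{The strata}

\begin{lem}\label{l:irrel}
Suppose that $m\in\CM$ has non-dominant type at some $y\in C$. Then both fibers at $m$ of any object of $\CD$ vanish.
\end{lem}

\begin{proof}
Let $\eta$ be the type. We have $\langle\alpha,\eta\rangle<0$ for some $\alpha$ of type U. By weak approximation, we can trivialize the generic $H$-bundle so that $m$ is given by $t_y^{-\eta}$ at $y$. Choose a rational function $\phi$ with a simple pole at $y$. We also require it to vanish to high order at each other point that equals $x$ or has non-zero type.

Then $u_{-\alpha}(s\phi)$, for $s\in\BA^1$, is a family of modifications of $m$ to itself. By the residue theorem, the resulting function on $\BA^1$ is linear and non-zero. So a constant sheaf on $\BA^1$ is isomorphic to its twist by the exponential, and must be zero.
\end{proof}

\begin{lem}\label{l:strata}
Let $\eta$ be dominant, and let $\CX_\eta\subset\CX$ correspond to $\CM_\eta$. The reduced stack $\CM_\eta$ is smooth of dimension $|\eta|$, and $\Shv(\CX_\eta)$ is a category of twisted sheaves on $\on{pt}/H_\eta$.
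\end{lem}

\begin{proof}
Choose a congruence subgroup $H^n\subset H_\eta$ with $n\geq 1$, and let $\Bun_H^n$ classify $H$-bundles with a structure of level $n$ at $x$. By \cite{DS}, any family of these is, locally on the base, a modification of the trivial one. So the quotient of $\Bun_H^n$ by modifications is $B\Gamma$, up to sheafification. Here $\Gamma$ is the group of rational maps $C\dashrightarrow H$ that are congruent to $1$ modulo $t^n$.

A neighborhood of $1\in H$ is isomorphic to a neighborhood of $0$ in a vector space. This identifies $\Gamma$ with the prestack of rational maps to that vector space that vanish to order $n$ at $x$. Scaling contracts this prestack to a point. Hence $\Shv(B\Gamma)\simeq\Vect$.

The map $\Bun_H^n/(H_\eta/H^n)\to\CM_\eta$ is a monomorphism, and it is bijective on $\BC$-points. So it is an isomorphism at the reduced level over a non-empty open substack. Since modifications act transitively, through the smooth correspondences \eqref{e:corr}, the same holds everywhere.

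The twisting is trivial on $\CX_0$, so on $\CX_\eta$ it is pulled back from $\on{pt}/H_\eta$. Finally, $\dim\Bun_H=0$ by Riemann--Roch, and the dimension follows from Lemma \ref{l:orbits}(b).
\end{proof}

\sssec{}\label{sss:simple}

By Lemma \ref{l:irrel}, $\CD$ is glued from the strata $j_\eta:\CX_\eta\to\CX$ with $\eta$ dominant. Since $H_\eta$ is connected, the perverse sheaves on such a stratum are either zero, or are the sums of copies of a single rank one object $\CL_\eta$. If $\eta$ is strictly dominant, then $\Shv(\CX_\eta)\simeq\Vect$.

Thus $\CC$ is the heart of a t-structure on $\CD$, and its objects have finite length. The irreducible objects are the middle extensions $\IC_\eta$ of the $\CL_\eta$. Put
$$\Delta_\eta=H^0(j_{\eta,!}\CL_\eta),\qquad\Vac=\IC_0.$$
The object $\Vac$ is the clean extension of an exponential sheaf on $\Bun_H$.

Let $i_\eta^*$ and $i_\eta^!$ be the two fiber functors at $t^{-\eta}$, shifted by $[-|\eta|]$ and $[|\eta|]$ respectively. On $\CC$ they take values in degrees $\le0$ and $\ge0$, and $H^0(i_\eta^!\CF)=\Hom(\Delta_\eta,\CF)$.

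\ssec{Statement of the main results}

\sssec{}

The metaplectic Satake equivalence \cite{FL,GL1} attaches to $V\in\Rep(G^\sharp)$ a twisted spherical perverse sheaf $\Sat(V)$. For the irreducible module $V_\lambda$, it is the middle extension from the orbit $\Gr^\lambda$.

Convolution at $x$ defines an action $\CF\mapsto\CF\star V$ on $\CD$, which is compatible with duality. The fiber of $\CF\star V$ at $g$ is the cohomology of $\CF(g\cdot-)\otimes\Sat(V)$. We will see in Proposition \ref{p:conv} that this action preserves $\CC$.

Put $\CR=\CO(G^\sharp/T^\sharp)$ and $\ind(\CF)=\CF\star\CR$. Let $\CH$ be the category of those $\CR$-modules in $\on{Ind}(\CC)$ that are quotients of some $\ind(\CF)$. This is the category $\CC\otimes_{\Rep(G^\sharp)}\Rep(T^\sharp)$ of graded Hecke eigen-objects, see \cite{AG}. Its objects can be twisted by characters of $T^\sharp$.

\sssec{}

Let $\Vect^\Lambda_\bq$ be the braided category of $\Lambda$-graded vector spaces in which the braiding of a vector of degree $\lambda$ with itself is $\bq(\lambda)=(-1)^{|\lambda|}q(\lambda)$. Recall that the Nichols algebra of an object is the image of its tensor algebra in its shuffle algebra.

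\begin{thm}\label{t:A}
Let $(G,H,\chi)$ be a spherical datum, and let $q$ be trivial on $H$.

\noindent{\em(a)} There is a unique Nichols algebra $\fB$ in $\Vect^\Lambda_\bq$, generated in degrees $<0$, with character \eqref{e:char}. Its factorization algebra is the algebra $\Omega$ of Sect.~\ref{sss:factor}.

\noindent{\em(b)} If $\Pi$ is linearly independent and $q$ avoids small torsion, then $\fB$ has one generator of degree $-\nu$ for each $\nu\in\Pi$, and no others.
\end{thm}

Let $\CZ$ be the category of finite-dimensional Yetter--Drinfeld $\fB$-modules in $\Vect^\Lambda_\bq$.

\begin{thm}\label{t:B}
For every spherical datum, and every $q$ that is trivial on $H$, the Jacquet functor induces an equivalence $\CH\simeq\CZ$.
\end{thm}

\begin{cor}
In the four cases of Sect.~\ref{sss:sporadic}, $\CH$ is the category of finite-dimensional graded modules over the double of a Nichols algebra of type $\fg(2,6)$, $\fg(4,6)$, $\fg(8,6)$ and $\mathfrak{el}(5;5)$, respectively.
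\end{cor}

\begin{proof}
Theorem \ref{t:A}(b) applies. The generalized Dynkin diagram of $\fB$ is a triangle, formed by the $\nu_i$ and labeled by $-1$, with two tails. The even roots are the coroots of $G$, and the odd roots form $\Theta$. These data single out the stated entries in the lists of \cite{He2,AA}.
\end{proof}

\section{Cohomology along semi-infinite orbits}\label{s:est}

In this section we prove the estimates on which the rest of the paper depends. We view objects of $\CC$ as sheaves on $\Gr$ by $*$-pullback.

\ssec{The basic estimate}

The gerbe has an $N(\bF)$-equivariant trivialization on $S_\mu$. For $\CF\in\CC$, put
$$J_\mu(\CF)=R\Gamma_c(S_\mu,\CF)[-|\mu|].$$
By Lemma \ref{l:orbits}(c), this complex is finite-dimensional.

\begin{prop}\label{p:conv}
Let $\CF\in\CC$.

\noindent{\em(a)} $J_\mu(\CF)$ lies in degrees $\le0$, and $H^0J_\eta(\IC_\eta)\neq0$.

\noindent{\em(b)} $\CF\star V_\lambda$ lies in $\CC$, and it is semisimple if $\CF$ is.

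\noindent{\em(c)} For dominant $\eta$, the space $H^0i_\eta^*(\CF\star V_\lambda)$ is a quotient of $H^0J_{\eta-\lambda}(\CF)$.
\end{prop}

\begin{proof}
The fibers of $\CF$ along $O_\eta$ lie in degrees $\le-|\eta|$. By Proposition \ref{p:dim}, the bound in (a) follows, and it also holds for any locally closed subset of $S_\mu$. The support of $\IC_\eta$ meets $S_\eta$ in the non-empty finite set $S_\eta\cap O_\eta$. This proves (a).

The fiber of $\CF\star V_\lambda$ at $t^{-\eta}$ is computed on $t^{-\eta}\ol{\Gr}{}^\lambda$. Let $Z$ be an irreducible component of a piece $t^{-\eta}\Gr^{\lambda'}\cap O_{\eta'}$. It is stable under the connected group $H_\eta$.

For any point of $\Gr^{\lambda'}$, the elements of $G(\bO)$ that move it into the open cell $B(\bO)t^{\lambda'}$ form a non-empty open set. By Lemma \ref{l:orbits}(a), this set meets $B(\bO)K_\eta$, and hence $K_\eta$. So a dense open part of $Z$ lies in $t^{-\eta}N(\bO)t^{\lambda'}\subset S_{\eta-\lambda'}$. Therefore
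$$2\dim Z\le|\eta'-\eta+\lambda'|.$$

On $Z$, the fibers of $\CF$ lie in degrees $\le-|\eta'|$. Those of $\Sat(V_\lambda)$ lie in degrees $\le-|\lambda'|$, with strict inequality if $\lambda'\neq\lambda$. Hence $i_\eta^*(\CF\star V_\lambda)$ lies in degrees $\le0$. Together with duality, this gives $\CF\star V_\lambda\in\CC$.

The same count shows that the complement of $t^{-\eta}N(\bO)t^\lambda$ contributes only in negative degrees. This cell is open in $t^{-\eta}\ol{\Gr}{}^\lambda$ and closed in $S_{\eta-\lambda}$. So its top cohomology surjects onto $H^0i_\eta^*(\CF\star V_\lambda)$, and is a quotient of $H^0J_{\eta-\lambda}(\CF)$. This proves (c).

Finally, let $\CF$ be semisimple. By the decomposition theorem, $\CF\star V_\lambda$ is a sum of middle extensions on $\CM$. So $H^0j_\eta^!\to H^0j_\eta^*$ is an isomorphism on it, for every $\eta$. By induction on the number of strata, it is semisimple in $\CC$.
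\end{proof}

\ssec{Reduction to rank one}

\sssec{}\label{sss:rank1}

Fix a simple root $\alpha$. Restrict $\CF$ to $\Gr_{P_\alpha}$, and take the $!$-direct image to $\Gr_{L_\alpha}$. Let $J^\alpha_\eta(\CF)$ be the fiber of the result at $t^{-\eta}$, shifted by $[-|\eta|]$. It is computed on a closed subset of $S_\eta$. So it lies in degrees $\le0$, and $H^0J^\alpha_\eta(\CF)$ is a quotient of $H^0J_\eta(\CF)$.

The group $H\cap P_\alpha$ is $\BG_a$ or $\BG_m$. The direct image is equivariant for its loop group, against $\exp(\chi)$. Indeed, a loop can be approximated by a rational function on $C$, which acts by a modification, and the character is given by the residue theorem. Only the orbits through $t^{-\eta}$ with $n:=\langle\alpha,\eta\rangle\ge0$ can carry such a sheaf.

Let $Z_{\mu,\eta}$ be the intersection of this orbit with the image of $S_\mu$ in $\Gr_{L_\alpha}$. We find that $J_\mu(\CF)$ is a finite iterated extension of the complexes
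\begin{equation}\label{e:pieces}
J^\alpha_\eta(\CF)\otimes R\Gamma_c(Z_{\mu,\eta},\Psi\otimes\exp(\chi))[|\eta-\mu|],
\end{equation}
where $\Psi$ is a rank one local system of finite order.

\sssec{}\label{sss:tree}

Let $\alpha$ be of type U. The orbit consists of the points $u_{-\alpha}(z)t^{-\eta}$, with $z\in\bF/t^n\bO$. Such a point lies in $Z_{\mu,\eta}$ for $\mu=\eta-k\ca$, where $\on{val}(z)=n-k$. Thus $Z_{\mu,\eta}$ is a point for $k=0$, and is $\BG_m\times\BA^{k-1}$ for $k>0$. The function $\chi$ vanishes on it for $k\le n$. It is a coordinate on $\BG_m$ for $k=n+1$, and is non-constant and affine-linear along $\BA^{k-1}$ for $k>n+1$.

Let $\alpha$ be of type T. In the Bruhat--Tits tree, $\BG_m$ preserves an apartment, and $B$ fixes an end that does not belong to it. The orbit consists of the vertices at distance $n$ from the apartment. We sort them by their projection to the apartment, and by the place where they branch off the ray to the fixed end. This gives the following pieces:

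\begin{itemize}

\item a point, for $\mu=\eta$;

\item $\BG_m\times\BA^{k-1}$, for $\mu=\eta-k\ca$ with $0<k<n$;

\item $(\BP^1-\{0,1,\infty\})\times\BA^{n-1}$, for $\mu=\eta-n\ca$, if $n>0$;

\item for each sign and each $m>0$, a piece with $\mu=\eta-n\ca-m\nu_\alpha^\pm$, which is a point if $n=0$ and is $\BG_m\times\BA^{n-1}$ if $n>0$.

\end{itemize}

\begin{prop}\label{p:strict}
For $\mu\neq0$, the complex $J_\mu(\Vac)$ lies in degrees $\le-1$.
\end{prop}

\begin{proof}
Otherwise, take $\mu\neq0$ with $H^0J_\mu(\Vac)\neq0$ and $|\mu|$ maximal. Since $\mu<0$, there is a simple root with $\langle\alpha,\mu\rangle<0$. One of the complexes \eqref{e:pieces} has non-zero $H^0$, and its index satisfies $\eta>\mu$. Then $H^0J_\eta(\Vac)\neq0$, so $\eta=0$ by maximality.

But for $\eta=0$ and $\mu\neq0$, the second factor in \eqref{e:pieces} lies in negative degrees. In type T this holds because $Z_{\mu,0}$ is finite. In type U it holds because $\chi$ is non-constant.
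\end{proof}

\ssec{Euler characteristics}

Put $\Xi_\CF=\sum_\mu\Eu(J_\mu(\CF))\,e^\mu$. An arc in $X$ meets each color with non-negative multiplicity, so $S_\mu\cap O_0$ is empty unless $\mu\in-\BN\Pi$. Moreover, $S_0\cap O_0$ is a point. Thus $\Xi_{\Vac}$ is supported on $-\BN\Pi$ and has constant term $1$.

\begin{prop}\label{p:Euler}
We have
$$\Xi_{\Vac}=\prod_{\alpha>0}(1-e^{-\ca})\cdot\prod_{\beta\in\Theta^+}(1+e^{-\beta})^{-1}.$$
For every $\CF\in\CC$, the ratio $\Xi_\CF/\Xi_{\Vac}$ is a $W$-invariant Laurent polynomial.
\end{prop}

\begin{proof}
Fix a simple root $\alpha$. By \eqref{e:pieces} and Sect.~\ref{sss:tree}, we have $\Xi_\CF=\sum_\eta\Eu(J^\alpha_\eta(\CF))\,\epsilon_\eta$, where
$$\epsilon_\eta=e^\eta\cdot
\begin{cases}
1-e^{-(n+1)\ca}&\text{in type U},\\
1-e^{-n\ca}&\text{in type T, for }n>0,\\
(1-e^{-\ca})(1+e^{-\nu_\alpha^+})^{-1}(1+e^{-\nu_\alpha^-})^{-1}&\text{in type T, for }n=0.
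\end{cases}$$
In each case, $\epsilon_\eta/\epsilon_0$ is an $s_\alpha$-invariant Laurent polynomial. It is homogeneous for the grading $\deg_\alpha=\langle2\rho-\alpha,-\rangle$, of degree $\deg_\alpha(\eta)\le|\eta|$.

It follows that the degrees in $\Xi_\CF/\epsilon_0$ are bounded above, and that each homogeneous component is an $s_\alpha$-invariant Laurent polynomial. For $\CF=\Vac$, this series is $1$ plus terms of negative degree. Hence $\Xi_\CF/\Xi_{\Vac}$ is $s_\alpha$-invariant.

As $\alpha$ was arbitrary, the ratio is $W$-invariant. Its support lies below finitely many coweights, so it contains finitely many dominant elements, and is therefore finite.

Now write, in the unique possible way,
$$\Xi_{\Vac}=\prod_{\alpha>0}(1-e^{-\ca})\cdot\prod_{\beta>0}\bigl(1-(-1)^{|\beta|}e^{-\beta}\bigr)^{-\theta(\beta)},\qquad\theta(\beta)\in\BZ.$$
Put $\theta_\alpha=\theta$ in type U, and $\theta_\alpha=\theta-\delta_{\nu_\alpha^+}-\delta_{\nu_\alpha^-}$ in type T. The reflection $s_\alpha$ preserves the parity of $|\beta|$, and permutes the positive coroots other than $\ca$. So the properties of $\Xi_{\Vac}/\epsilon_0$ show that $\theta_\alpha$ is $s_\alpha$-invariant, and that it vanishes where $\deg_\alpha=0$.

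Since $s_\alpha(\nu_\alpha^\pm)=-\nu_\alpha^\mp$, the extension of $\theta$ to an even function on $\Lambda$ is $W$-invariant. Its value at $\nu_\alpha^\pm$ is $1$, or $2$ if these two coweights coincide. Every orbit in its support contains a positive element that is made negative by a simple reflection $s_\alpha$, and this element must be one of $\nu_\alpha^\pm$. Thus $\theta$ is the multiplicity function of $\Theta^+$.
\end{proof}

\section{The Jacquet functor}\label{s:Jac}

In this section we construct an exact functor from $\CC$ to factorization modules, and prove Theorem \ref{t:A}.

\ssec{The kernel}

Let $\BunBb$ be the closure of $\Bun_B$ in Drinfeld's compactification. The gerbe $\CG^T\otimes(\CG^G)^{-1}$ is trivial over $\Bun_B$. Let $\IC_B$ be the middle extension of the constant perverse sheaf, twisted by this gerbe. The orbit $S_\mu$ maps to a component of $\Bun_B$ of dimension $-|\mu|$.

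We quote three properties of $\IC_B$, none of which involves $H$. The first two are \cite[Theorem 4.1 and Proposition 3.2]{Ly}. For the compatibilities in (b), and for (c), see \cite[Parts V and VII]{GL2}, summarized in \cite[Sect.~5.6]{Ga1}. The untwisted form of (c) is in \cite{Ga2}.

\begin{thm}\label{t:kernel}
\hfill

\noindent{\em(a)} The $*$-restriction of $\IC_B$ to the locus of defect $\beta\cdot x$ is the constant perverse sheaf on $\Bun_B$, tensored with the weight $\beta$ part of $\Sym(\mathfrak n^\sharp[2])$.

\noindent{\em(b)} The convolution of $\IC_B$ with $\Sat(V)$ at $x$ is the sum of the translates of $\IC_B$ by the divisors $\lambda\cdot x$, with the weight spaces $V(\lambda)$ as multiplicities. This isomorphism is compatible with tensor products, and with modifications of the $B$-bundle away from $x$.

\noindent{\em(c)} The $!$-restriction of $\IC_B$ to $\ol S_\mu$ is the filtered colimit of the sheaves $t^{-\mu-\lambda}\Sat(V_\lambda)[|\mu+\lambda|]$, over dominant $\lambda\in\Lambda^\sharp$. The map from the $\lambda$-th term is obtained from the map from the $0$-th term for $\mu+\lambda$, by convolving with $\Sat(V_\lambda)$ and projecting, through {\em(b)}, onto the highest weight line.
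\end{thm}

\ssec{Zastava spaces}

\sssec{}

Choose a basis of the weight lattice consisting of weights $\xi$ with $f_\xi$ regular. Let $\Lambda^{\on{neg}}$ be the monoid generated by the negatives of the dual basis; it contains every $\mu\le0$. Let $\Conf$ be the space of $\Lambda^{\on{neg}}$-valued divisors on $C$, and let $\Conf_x$ be its version with an arbitrary coefficient at $x$. We write $\iota_\mu$ for the point $\mu\cdot x$.

Following \cite{SW}, let
$$\CY\subset\CM\underset{\Bun_G}\times\BunBb$$
be the open locus where, at the generic point of $C$, the section lands in the open $B$-orbit. The divisors of the $f_\xi$, taken with a minus sign, define a map $\pi:\CY\to\Conf_x$. Its fiber over $\mu\cdot x$ is $\ol S_\mu$.

Off the divisor and $x$, the bundle $E$ is canonically trivialized. So $\CY$ is a closed subfunctor of the Beilinson--Drinfeld Grassmannian, and it factorizes. In a fixed degree, its part over $\CM_{\le\eta}$ is of finite type: the degree of the defect is bounded, and so are the poles of the saturated $B$-bundle, as in Lemma \ref{l:orbits}(c). Thus $\pi$ is projective on that part.

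For $\CF\in\CC$, let $\CF_\CY$ be the $*$-restriction of $\CF\boxtimes\IC_B$ to $\CY$. We define the \emph{Jacquet functor} by
$$\fJ(\CF)=\pi_*(\CF_\CY).$$

\begin{prop}\label{p:transv}
The sheaf $\CF_\CY$ is perverse, and it agrees with the $!$-restriction of $\CF\boxtimes\IC_B$. For $\CF=\IC_\eta$, it is the middle extension of a rank one connection on the preimage of $\CM_\eta\times\Bun_B$.
\end{prop}

\begin{proof}
Fix a point of $\CY$, with underlying bundle $E$. At a general point of $C$, the two reductions split the fiber of $\fg_E$ as $\mathfrak h\oplus\mathfrak b$. By Serre duality, $H^1(C,\fg_E)$ is spanned by simple poles at finitely many general points. We may take each residue tangent to a one-parameter subgroup $e$ of $H$ or of $B$.

Let $w$ be a coordinate at such a point. The corresponding class is, up to sign, the derivative at $s=0$ of the family of loops $e(s/w)$ if $e$ is additive, and of $e(1-s/w)$ if $e$ is multiplicative.

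These families give two smooth parameter spaces, one for $H$ and one for $B$. Let $\CW$ be the product of the correspondence \eqref{e:corr} with its analog for $\BunBb$. It has two smooth maps
$$p,r:\CW\to\CM\times\BunBb,$$
given by forgetting and by regluing. The pullbacks of $\CF\boxtimes\IC_B$ along $p$ and $r$ differ by a rank one connection.

Let $\CW'$ be the base change of $\CY$ along $p$. By the choice of families, the fibers of $r$ are transversal to the diagonal of $\Bun_G$, near $s=0$. So $r$ remains smooth on $\CW'$ there. Thus $\CW'$ is smooth both over $\CY$ and over $\CM\times\BunBb$, and the relative dimensions agree since $\dim\Bun_G=0$.

It follows that the restriction to $\CY$ is non-characteristic, and that $\CF_\CY$ is isomorphic to $\CF\boxtimes\IC_B$, smooth-locally and up to a rank one connection. This gives all the assertions.
\end{proof}

\sssec{}\label{sss:factor}

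By Proposition \ref{p:transv}, $\fJ$ commutes with duality. Put $\Omega=\fJ(\Vac)$. It is supported on $\Conf$, and does not depend on $x$.

Let us add to a point of $\CY$ a second point, lying over a disjoint divisor in $\Conf$. Suppose that the second point has no defect and that its section lands in $X$. Then this operation is a modification of the $H$-bundle and of the $B$-bundle. So, on this open locus, the pullback of $\CF_\CY$ is $\CF_\CY\boxtimes\Vac_\CY$.

By Proposition \ref{p:transv}, neither side has a constituent supported off this locus. The isomorphism therefore extends uniquely, and it is associative. Hence $\Omega$ is a factorization algebra, and $\fJ(\CF)$ is a factorization module over it.

Because $\IC_B$ is shifted by $[-|\mu|]$, exchanging divisors of degrees $\mu$ and $\mu'$ introduces the Koszul sign $(-1)^{|\mu||\mu'|}$. We absorb this sign into the factorization structure of $\CG^T$. The result is the factorization gerbe attached to $\bq$.

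\begin{prop}\label{p:exact}
For $\CF\in\CC$, the sheaf $\fJ(\CF)$ is perverse, with regular singularities. The functor $\fJ$ is exact and faithful, and
\begin{equation}\label{e:fibers}
H^0\iota_\mu^*\fJ(\CF)=H^0J_\mu(\CF),\qquad
\sum_\mu\Eu(\iota_\mu^*\fJ(\CF))\,e^\mu=\frac{\Xi_\CF}{\prod_{\alpha>0}(1-e^{-\ell_\alpha\ca})}.
\end{equation}
\end{prop}

\begin{proof}
By Theorem \ref{t:kernel}(a), $\iota_\mu^*\fJ(\CF)$ is a finite iterated extension of the complexes $J_{\mu+\beta}(\CF)\otimes\Sym(\mathfrak n^\sharp[2])_\beta$. Those with $\beta\neq0$ lie in degrees $\le-2$. This gives \eqref{e:fibers}, and shows that $\iota_\mu^*\fJ(\CF)$ lies in degrees $\le0$. By Proposition \ref{p:strict}, $\iota_\mu^*\Omega$ lies in degrees $\le-1$ for $\mu\neq0$.

By factorization and translation invariance, the restriction of $\fJ(\CF)$ to a diagonal stratum is built from connections on the complete curve $C$. So it is lisse and regular. On a stratum with $k$ moving points, its fibers lie in degrees $\le-k$. Hence $\fJ(\CF)$ lies in perverse degrees $\le0$, and by duality it is perverse.

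Faithfulness follows from Proposition \ref{p:conv}(a).
\end{proof}

\ssec{From factorization algebras to Hopf algebras}

We restrict to a small disc around $x$ and apply Riemann--Hilbert. We then use the following dictionary. It originates in \cite{BFS}, and its general form is due to Lurie; see \cite[Sect.~29]{GL2}, \cite[Sect.~3.4]{Ga1} and \cite{KS,CF}.

\begin{thm}\label{t:dict}
\hfill

\noindent{\em(a)} Perverse factorization algebras on $\Conf$, constructible along the diagonals and twisted by the gerbe of $\bq$, correspond to connected Hopf algebras $\fB$ in $\Vect^\Lambda_\bq$ that are supported on $\Lambda^{\on{neg}}$ and have finite-dimensional components. The Nichols algebra on a given set of generators corresponds to the middle extension from configurations of distinct points colored by these generators.

\noindent{\em(b)} Perverse factorization modules with support bounded above correspond to Yetter--Drinfeld $\fB$-modules $\sM$ with finite-dimensional components and weights bounded above. The algebra itself corresponds to the unit module. Denoting by $\Delta(\mu)$ and $\nabla(\mu)$ the Verma and dual Verma modules, we have
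$$\iota_\mu^!\sM=R\Hom(\Delta(\mu),\sM),\qquad\iota_\mu^*\sM=R\Hom(\sM,\nabla(\mu))^*,$$
and $\sum_\mu\Eu(\iota_\mu^*\sM)\,e^\mu=\ch(\sM)/\ch(\fB)$.
\end{thm}

We denote by $\sL(\mu)$ the irreducible module with highest weight $\mu$. It is the middle extension from the locus where the coefficient of $x$ equals $\mu$.

\sssec{Proof of Theorem \ref{t:A}(a)}

Let $\fB$ be the Hopf algebra of $\Omega$. By \eqref{e:fibers} and Proposition \ref{p:Euler}, its character is \eqref{e:char}.

By the decomposition theorem, $\Omega$ is canonically a sum of middle extensions from the diagonal strata. Let $U_\mu$ be the multiplicity space of the main diagonal in degree $\mu$. By factorization, the local system attached to any other stratum is the external product of the corresponding $U_\mu$. So $\Omega$ is the middle extension from configurations colored by a basis of $\bigoplus U_\mu$, and $\fB$ is the Nichols algebra of this space.

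Finally, a Nichols algebra is determined by its character. Indeed, the number of generators in degree $\mu$ is the codimension, in that degree, of the Nichols algebra on the generators of degree $>\mu$. \qed

\sssec{}\label{sss:ss}

By Proposition \ref{p:Euler}, $\ch\fJ(\CF)=\Xi_\CF/\Xi_{\Vac}$ is a Laurent polynomial. So $\fJ$ takes values in $\CZ$.

If $\CF$ is semisimple, then so is $\fJ(\CF)$. To see this, apply the decomposition theorem and group the summands by the coefficient $\mu$ of $x$. Each group is a factorization submodule, and is a sum of copies of $\sL(\mu)$.

\ssec{Generation by colors}

In this subsection we prove Theorem \ref{t:A}(b). So we assume that $\Pi$ is linearly independent and that $q$ avoids small torsion.

\begin{lem}\label{l:adjacent}
Suppose that $\nu\in\Pi$ is not moved by $\alpha$. Then $\langle\alpha,\nu\rangle\le0$. If equality holds and $\alpha$ is of type T, then $b(\nu,\nu_\alpha^+)=1$.
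\end{lem}

\begin{proof}
By Proposition \ref{p:Euler}, $J_{-\nu}(\Vac)\neq0$. So $J^\alpha_\eta(\Vac)\neq0$ for some $\eta$ with $\langle\alpha,\eta\rangle\ge0$, such that $\eta+\nu$ is a sum of colors moved by $\alpha$. Since $\eta\in-\BN\Pi$, linear independence forces $\eta=-\nu$.

If $\langle\alpha,\eta\rangle=0$ and $\alpha$ is of type T, the torus $H\cap P_\alpha$ fixes $t^{-\eta}\in\Gr_{L_\alpha}$. It acts on the fiber of the gerbe by the Kummer sheaf with monodromy $b(\eta,\nu_\alpha^+)^{\pm1}$. A non-zero equivariant sheaf exists there only if this monodromy is trivial.
\end{proof}

\sssec{}

For a linearly independent family $\Pi'\subset\Lambda$, consider the Nichols algebra in $\Vect^\Lambda_\bq$ with generators of these degrees. Let $R(\Pi')$ be the set of degrees of its PBW generators, together with their negatives. A PBW generator of degree $\beta$ has height at least the order of $\bq(\beta)$. We have $R(w\Pi')=wR(\Pi')$ for $w\in W$, since $\bq$ is $W$-invariant.

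Let $\gamma\in\Pi'$ be such that $\bq(\gamma)\neq1$. For $\nu\in\Pi'-\{\gamma\}$, let $m_\nu$ be the least $m\ge0$ for which $\bq(\gamma)^{m+1}=1$ or $\bq(\gamma)^m\,b(\gamma,\nu)=1$. Heckenberger's reflection theorem \cite{He1} says that
$$R(\Pi')=R\bigl(\{-\gamma\}\cup\{\nu+m_\nu\gamma\}\bigr).$$

Suppose that $\gamma=\ca$, and that $0\le-\langle\alpha,\nu\rangle<\ell_\alpha$ for all the other $\nu\in\Pi'$. Then $m_\nu=-\langle\alpha,\nu\rangle$, and the reflected family is $s_\alpha\Pi'$. In this case $R(\Pi')$ is $s_\alpha$-invariant.

\sssec{}

For $\alpha$ of type U, this applies to $\Pi'=\Pi$, by Lemma \ref{l:adjacent}.

For $\alpha$ of type T, we first reflect at $\nu_\alpha^+$. We have $\bq(\nu_\alpha^+)=-1$ and $b(\nu_\alpha^+,\nu_\alpha^-)=q(\ca)\neq1$. So the new family consists of $-\nu_\alpha^+$, of $\ca$, and of the elements $\nu+m_\nu\nu_\alpha^+$ for $\nu$ not moved by $\alpha$. Here $m_\nu=0$ if $b(\nu,\nu_\alpha^+)=1$, and $m_\nu=1$ otherwise. By Lemma \ref{l:adjacent}, this family satisfies the required inequalities.

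Thus $R(\Pi)$ is $W$-invariant. It contains the simple coroots and the $\nu_\alpha^\pm$, and hence all coroots and all of $\Theta$.

By \eqref{e:char}, $\fB$ has a generator in each degree $-\nu$, for $\nu\in\Pi$. We have shown that the character of the subalgebra that they generate is at least \eqref{e:char}, coefficient by coefficient. So this subalgebra is $\fB$. \qed

\section{Proof of the equivalence}\label{s:equiv}

In this section we prove Theorem \ref{t:B}. The parameter $q$ is again arbitrary.

\ssec{Passing to the limit}

\sssec{}

Theorem \ref{t:kernel}(b) gives isomorphisms $\fJ(\CF\star V)\simeq\fJ(\CF)\otimes V$, compatible with tensor products. Here $V$ acts on $\CZ$ through its restriction to $T^\sharp$, by shifts of the grading.

By Proposition \ref{p:transv} and base change, Theorem \ref{t:kernel}(c) gives
\begin{equation}\label{e:colim}
\iota_\mu^!\fJ(\CF)\simeq\underset{\lambda}{\on{colim}}\;i^!_{\mu+\lambda}(\CF\star V_\lambda).
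\end{equation}
The $0$-th term is a natural transformation $i^!_\eta\to\iota_\eta^!\circ\fJ$. For $\eta=\mu+\lambda$, the map from the $\lambda$-th term is the composite
\begin{equation}\label{e:struct}
i^!_\eta(\CF\star V_\lambda)\to\iota^!_\eta(\fJ(\CF)\otimes V_\lambda)\to\iota^!_\eta(\fJ(\CF)\otimes e^\lambda)=\iota_\mu^!\fJ(\CF).
\end{equation}

For $?\in\{!,*\}$, we write $h^?_\eta$ for the dimension of $H^0i^?_\eta$ on $\CC$, and of $H^0\iota^?_\eta$ on $\CZ$. By $\lambda\gg0$ we mean that $\lambda\in\Lambda^\sharp$ is sufficiently deep in the dominant chamber.

\begin{lem}\label{l:stable}
Let $\CF\in\CC$. Whenever $\mu+\lambda$ is dominant,
$$h^?_{\mu+\lambda}(\CF\star V_\lambda)\le h^?_\mu(\fJ(\CF)).$$
For $\lambda\gg0$, equality holds for all such $\mu$.
\end{lem}

\begin{proof}
For $?=*$, the inequality follows from Proposition \ref{p:conv}(c) and \eqref{e:fibers}. For $?={!}$, it follows by duality. The right-hand side is non-zero for only finitely many $\mu$. So \eqref{e:colim} gives the equality for $?={!}$, and duality gives it for $?=*$.
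\end{proof}

In particular, for semisimple $\CF$ and $\lambda\gg0$,
\begin{equation}\label{e:Steinberg}
\fJ(\CF)\simeq\bigoplus_k\sL(\mu_k)\quad\Longrightarrow\quad\CF\star V_\lambda\simeq\bigoplus_k\IC_{\mu_k+\lambda}.
\end{equation}

\ssec{Irreducible objects}

\begin{lem}\label{l:Clifford}
If $\CF\in\CC$ is semisimple, then $\ind(\CF)$ is semisimple of finite length. If $\CF$ is irreducible, the summands of $\ind(\CF)$ are twists of one another.
\end{lem}

\begin{proof}
Let $A=\Hom(\CF,\CF\star\CO(G^\sharp))$ be the endomorphism algebra of the free $\CO(G^\sharp)$-module on $\CF$. The group $G^\sharp$ acts on it, and
$$A^{G^\sharp}=\End(\CF),\qquad A^{T^\sharp}=\End(\ind(\CF)),\qquad(A\otimes\End V)^{G^\sharp}=\End(\CF\star V).$$
By the inequality in Lemma \ref{l:stable}, a given $\IC_\eta$ occurs in $\CF\star V_\lambda$ for only finitely many $\lambda$. So $A$ is finite-dimensional.

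Let $\mathfrak r$ be the radical of $A$. If $\mathfrak r\neq0$, then for a suitable $V$ the space $(\mathfrak r\otimes\End V)^{G^\sharp}$ is a non-zero nilpotent ideal in $\End(\CF\star V)$. This contradicts Proposition \ref{p:conv}(b). So $A$ is semisimple, and hence so is $A^{T^\sharp}$.

Any submodule of $\ind(\CF)$ is a sum of images of maps from objects $\ind(\CF')$ with $\CF'$ semisimple. Applying the above to $\CF\oplus\CF'$, we see that these images are direct summands. This proves the first assertion.

If $\CF$ is irreducible, then $A$ is a matrix algebra, because the connected group $G^\sharp$ fixes its center. Any two primitive idempotents of $A^{T^\sharp}$ are then linked by an eigenvector of $T^\sharp$. This proves the second assertion.
\end{proof}

\sssec{}

It follows that $\CH$ is the category of $\CR$-modules of finite length. For $\CE\in\CH$, the object $\fJ(\CE)$ is a module over $\CO(G^\sharp/T^\sharp)$. Let $\Je(\CE)$ be its fiber at the base point, so that $\Je\circ\ind=\fJ$.

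An irreducible $\CE$ is a summand of some $\ind(\CF)$. So $\fJ(\CE)$ is a non-zero vector bundle on the connected variety $G^\sharp/T^\sharp$. By induction on the length, the same is true for every non-zero $\CE$. Hence
$$\Je:\CH\to\CZ$$
is exact and faithful. This is the functor in Theorem \ref{t:B}.

\begin{prop}\label{p:irred}
The functor $\Je$ induces a bijection between isomorphism classes of irreducible objects.
\end{prop}

\begin{proof}
Let $\CF$ be semisimple, and let $A$ be as above. For a fixed representation $V$ and $\lambda\gg0$, the invariants of $G^\sharp$ in $V\otimes\End V_\lambda$ have the same dimension as $V^{T^\sharp}$. Using \eqref{e:Steinberg}, we get
$$\dim\End(\ind(\CF))=\dim A^{T^\sharp}=\dim\End(\CF\star V_\lambda)=\dim\End(\fJ(\CF)).$$
So $\Je$ is fully faithful on semisimple objects. By Sect.~\ref{sss:ss}, it sends them to semisimple objects. Hence it sends distinct irreducible objects to distinct irreducible objects.

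For strictly dominant $\eta$, the module $\sL(\eta)$ occurs in $\fJ(\IC_\eta)$, by Proposition \ref{p:conv}(a). Twisting by $\Lambda^\sharp$, which has finite index in $\Lambda$, we obtain every $\sL(\mu)$.
\end{proof}

\ssec{Extensions}

\begin{prop}\label{p:Ext}
Let $0\to\CS'\to\CE\to\CS\to0$ be a non-split extension of irreducible objects of $\CH$. Then its image under $\Je$ is non-split.
\end{prop}

\begin{proof}
Write $\Je(\CS)=\sL(\mu)$ and $\Je(\CS')=\sL(\mu')$. Suppose that $|\mu'|\ge|\mu|$. The other case is proved in the same way, with the arrows reversed and with $h^*$ in place of $h^!$.

Choose an irreducible $\CF'$ such that $\CS'$ is a summand of $\ind(\CF')$. By Lemma \ref{l:Clifford}, after twisting $\CE$ we may assume that every constituent $\sL(\mu_k)$ of $\fJ(\CF')$ satisfies $|\mu_k|\ge|\mu'|$.

Choose $\CF_0$ such that $\CS$ is a summand of $\ind(\CF_0)$. We have
$$\Ext^1(\ind(\CF_0),\ind(\CF'))=\underset{V\subset\CR}{\on{colim}}\;\Ext^1(\CF_0\star V^*,\CF').$$
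So there is an extension $0\to\CF'\to\CF\to\CF''\to0$ in $\CC$, with $\CF''$ semisimple, and a map $u:\CS\to\ind(\CF'')$, such that the pullback of $\ind(\CF)$ along $u$ is the pushout of $\CE$. After splitting off summands of $\CF''$, we may assume that $\CF'$ is the socle of $\CF$. Note that $u\neq0$.

Suppose that $\Je(\CE)$ splits. We then get a map $\sL(\mu)\to\fJ(\CF)$ that does not land in $\fJ(\CF')$, and so $h^!_\mu(\fJ(\CF))>h^!_\mu(\fJ(\CF'))$. By Lemma \ref{l:stable}, for $\lambda\gg0$ there is a map
$$\Delta_{\mu+\lambda}\to\CF\star V_\lambda$$
that does not land in $\CF'\star V_\lambda$.

Convolution preserves semisimplicity, and hence, by adjunction, it preserves socles. So $\CF'\star V_\lambda$ is the socle of $\CF\star V_\lambda$, and the image of our map is not irreducible. The socle of this image then contains some $\IC_\eta$ with $\eta<\mu+\lambda$. But by \eqref{e:Steinberg}, $\eta$ is one of the $\mu_k+\lambda$, and $|\mu_k|\ge|\mu|$. This is a contradiction.
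\end{proof}

\begin{cor}\label{c:ff}
The functor $\Je$ is fully faithful, and its essential image $\CZ'$ is closed under subquotients. Every object of $\CZ'$ embeds in some $\fJ(\CF)$.
\end{cor}

\begin{proof}
By Propositions \ref{p:irred} and \ref{p:Ext}, and by induction on the length, $\Je$ preserves socles. By a second induction, every submodule of $\Je(\CE)$ comes from a subobject of $\CE$. Applying this to the graph of a morphism, we see that $\Je$ is full.

Thus $\CZ'$ consists of the subquotients of the objects $\fJ(\CF)$, and each of these is a quotient of such an object. The same holds for $(q^{-1},-\chi)$. Duality now gives the last assertion.
\end{proof}

\ssec{Essential surjectivity}

For $d\in\BZ$, let $\CZ_{<d}\subset\CZ$ be the Serre subcategory of modules all of whose weights satisfy $|\mu|<d$.

\begin{lem}\label{l:kill}
Let $\sN\in\CZ'$ and $c\in\Ext^1(\Delta(\mu),\sN)$. There is a map $\sN\to\sN'$ in $\CZ'$ that kills $c$, and whose kernel lies in $\CZ_{<|\mu|}$.
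\end{lem}

\begin{proof}
By Corollary \ref{c:ff}, we may assume that $\sN=\fJ(\CF)$. By \eqref{e:colim}, $c$ comes from a class $\wt c\in H^1i^!_\eta(\CF\star V_\lambda)$, where $\eta=\mu+\lambda$ is strictly dominant.

Since $\Shv(\CX_\eta)\simeq\Vect$, the class $\wt c$ is a morphism $j_{\eta,!}\CL_\eta[-1]\to\CF\star V_\lambda$ in $\CD$. Its cone lies in degrees $\le0$. Let $\CF_1\in\CC$ be the $0$-th cohomology of the cone. The map $\CF\star V_\lambda\to\CF_1$ kills $\wt c$. Its kernel is a quotient of $H^{-1}(j_{\eta,!}\CL_\eta)$, whose constituents $\IC_{\eta'}$ satisfy $\eta'<\eta$. So $\fJ$ sends this kernel into $\CZ_{<|\eta|}$.

Define $\sN'\otimes e^\lambda$ as the pushout of
$$\fJ(\CF_1)\leftarrow\fJ(\CF)\otimes V_\lambda\to\fJ(\CF)\otimes e^\lambda.$$
It is a quotient of $\fJ(\CF_1)$, so $\sN'\in\CZ'$. The kernel of $\sN\to\sN'$ lies in $\CZ_{<|\mu|}$, and by \eqref{e:struct} this map kills $c$.
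\end{proof}

\begin{cor}\label{c:closed}
Let $|\mu|=d$. The essential image of $\CZ'$ in $\CZ/\CZ_{<d}$ is closed under extensions by $\sL(\mu)$, on either side.
\end{cor}

\begin{proof}
By duality, it is enough to consider an extension with quotient $\sL(\mu)$ and with subobject $\sN\in\CZ'$. In the quotient category, $\Delta(\mu)$ is isomorphic to $\sL(\mu)$. Moreover, $R\Hom(\Delta(\mu),-)=\iota_\mu^!$ vanishes on $\CZ_{<d}$. So the extension is represented by an exact sequence
$$0\to\sN\to\sE\to\Delta(\mu)\to0$$
in $\CZ$. Apply Lemma \ref{l:kill} to its class. In the quotient category, $\sE$ then embeds in $\sN'\oplus\sL(\mu)$, which lies in $\CZ'$.
\end{proof}

\sssec{Proof of Theorem \ref{t:B}}

By Corollary \ref{c:ff}, it remains to show that every $\sM\in\CZ$ lies in $\CZ'$.

Let $\sM_1\subset\sM$ be the smallest submodule with $\sM/\sM_1\in\CZ_{<d}$. Let $\sM^{(d)}$ be the quotient of $\sM_1$ by its largest submodule that lies in $\CZ_{<d}$. This subquotient of $\sM$ depends only on the image of $\sM$ in $\CZ/\CZ_{<d}$. Hence it lies in $\CZ'$ if and only if $\sM$ is isomorphic, in $\CZ/\CZ_{<d}$, to an object of $\CZ'$.

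We have $\sM^{(d)}=0$ for large $d$. Suppose that $\sM^{(d+1)}\in\CZ'$. In $\CZ/\CZ_{<d}$, the object $\sM$ is obtained from $\sM^{(d+1)}$ by finitely many extensions by modules $\sL(\mu)$ with $|\mu|=d$. By Corollary \ref{c:closed}, we get $\sM^{(d)}\in\CZ'$.

Since $\sM^{(d)}=\sM$ for sufficiently negative $d$, the theorem follows by descending induction. \qed

\end{document}
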